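\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{mainthm}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\KK}{\mathbb K}
\newcommand{\ff}{\mathbf f}
\newcommand{\cR}{\mathcal R}
\newcommand{\cB}{\mathcal B}
\newcommand{\sR}{\mathsf R}
\newcommand{\sA}{\mathsf A}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sym}{sym}

\begin{document}

\title[Billiard tables determined among all smooth domains]{An explicit infinite-dimensional family of billiard tables is spectrally determined among all smooth planar domains}
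\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a real-analytic planar domain which is close to a disk, has the symmetries of an ellipse, and satisfies an explicit nondegeneracy condition on one axis, is determined by its Neumann spectrum among all smooth planar domains. The competing domain is not assumed to be symmetric, analytic, convex, or close to the given one. The same conclusion holds, for the Dirichlet as well as the Neumann spectrum, on an open and dense set of nearly circular analytic domains with no symmetry. Far from the disk we obtain local determination, and hence rigidity under deformations that may break both symmetry and analyticity. The proof combines two kinds of periodic orbits. Those of rotation number $1/q$ show that the competing domain is analytic, and a few iterates of one $2$-periodic orbit determine its Taylor series.
\end{abstract}

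\maketitle

\section{Introduction}

In this article a \emph{smooth domain} is a bounded connected open subset of $\RR^2$ with $\mathscr C^\infty$ boundary. It is a \emph{Birkhoff table} if it is convex and its curvature $\kappa$ never vanishes. A billiard trajectory in a table $\Omega$ travels along chords and is reflected with equal angles at $\partial\Omega$. The \emph{length spectrum} $\mathscr L(\Omega)$ consists of the lengths of the periodic trajectories, iterates included, and of the multiples of the perimeter. We measure the distance between tables by the $\mathscr C^n$ norms of the difference of their support functions.

\subsection{Periodic Orbits, Laplace Spectrum, and Spectral Determination}

Let $\lambda_k^2$ be the Dirichlet or the Neumann eigenvalues of $\Omega$. They are tied to the billiard by the \emph{wave trace}
\[
\Theta(t)=\sum_k\cos(t\lambda_k),
\]
whose singularities at positive times lie in $\mathscr L(\Omega)$ \cite{AM,GM,PS}. This relation is a main motivation for the study of length spectral rigidity \cite{DKW,FKS}, because it gives access to the following problems of Kac \cite{Kac} and Sarnak \cite{Sa}.

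\medskip
\textbf{Question 1 (Determination).} \textit{Which smooth domains are determined by their eigenvalues, up to isometry, among all smooth domains?}

\medskip
\textbf{Question 2 (Rigidity).} \textit{Must a continuous isospectral family of smooth domains consist of congruent domains?}
\medskip

Most positive results impose a symmetry, and often analyticity, on \emph{both} of the domains being compared. Our aim is to impose nothing on the second one.

\subsection{Main Result}

A table is \emph{dihedrally symmetric} if it is invariant under the reflections in two perpendicular lines. A \emph{double normal} is a chord orthogonal to the boundary at both ends, that is, a $2$-periodic orbit. Double normals correspond to critical points of the width, seen as a function of the direction. We call a double normal \emph{simple} if this critical point is nondegenerate and no other double normal has the same length.

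\begin{mainthm}
There are an integer $n$ and a $\mathscr C^n$-neighborhood $\mathcal N$ of the unit disk in the space of Birkhoff tables with the following properties.
\begin{enumerate}
\item[(A)] Let $\Omega\in\mathcal N$ be analytic and dihedrally symmetric, and suppose that one of its two axes is a simple double normal. Then every smooth domain with the same Neumann spectrum as $\Omega$ is congruent to $\Omega$.
\item[(B)] There is a set $\mathcal U\subset\mathcal N$, open and dense in the $\mathscr C^\infty$ topology, such that if $\Omega\in\mathcal U$ is analytic, then every smooth domain with the same Dirichlet spectrum, or with the same Neumann spectrum, is congruent to $\Omega$.
\end{enumerate}
\end{mainthm}

\begin{remark}
\textbf{(i)} Part (A) applies to every support function $1+\sum_{k\ge1}h_k\cos2k\psi$ close to $1$ whose coefficients decay exponentially and satisfy $|h_1|>\sum_{k\geq2}k^2|h_k|$. It also applies to every analytic dihedrally symmetric table close to a noncircular ellipse of small eccentricity.

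\textbf{(ii)} Any table of $\mathcal N$ can be moved into $\mathcal U$ by adding to its support function a trigonometric polynomial that is arbitrarily small in any prescribed norm. Thus $\mathcal U$ is also dense in the analytic topologies.
\end{remark}

Closeness to the disk is needed only to locate the competing domain and its periodic orbits. Without it we get a local statement.

\begin{theorem}\label{thm:local}
Let $\Omega$ be an analytic Birkhoff table whose perimeter is not the length of a periodic orbit, and let $\gamma$ be a double normal of length $L$. Assume one of the following.
\begin{enumerate}
\item[(A)] The boundary condition is Neumann, $\Omega$ is dihedrally symmetric, $\gamma$ is an axis, and the curvature $\kappa$ at its ends satisfies $\frac12<(1-L\kappa)^2\neq1$. Put $\cR=\{1,2\}$.
\item[(B)] The Taylor series of $\partial\Omega$ at the ends of $\gamma$ lie in the open dense set of Theorem~\ref{thm:generic}. Put $\cR=\{1,2,4,5,7\}$.
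\end{enumerate}
Assume also that for $r\in\cR$ the number $2rL$ is not a multiple of the perimeter, and that $\gamma^r$ is the only periodic orbit of this length. Then every smooth table that is isospectral and sufficiently $\mathscr C^4$-close to $\Omega$ is congruent to $\Omega$. In particular, every $\mathscr C^4$-continuous isospectral family of smooth tables through $\Omega$ is trivial.
\end{theorem}

\begin{corollary}\label{cor:ellipse}
For all eccentricities outside a countable set, case (A) of Theorem~\ref{thm:local} applies to every analytic dihedrally symmetric table that is sufficiently $\mathscr C^4$-close to an ellipse of that eccentricity.
\end{corollary}

These results have three limitations. The given table must be analytic. The data are eigenvalues, and we make no claim about the length spectrum alone. Finally, the restriction to the Neumann condition in (A) comes from a sign in the proof; see Remark~\ref{rem:dirichlet}.

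\subsection{Comparison with Previous Literature}

Our starting point is the theorem of Fierobe, Kaloshin and Sorrentino \cite{FKS}: a dihedrally symmetric table near an ellipse has no nontrivial length-isospectral deformation \emph{that keeps the symmetry}. It builds on the work of De Simoi, Kaloshin and Wei \cite{DKW} on axially symmetric tables near the disk. Neither paper needs analyticity. For analytic tables and the Neumann spectrum, Corollary~\ref{cor:ellipse} drops the symmetry of the deformation, and the Main Theorem drops the deformation as well.

The closest result on Question 1 is due to Hezari and Zelditch \cite{HZ3}. Using the local Birkhoff theorem of \cite{ADK}, they showed that ellipses of small eccentricity are determined among all smooth domains, for both boundary conditions. Part (A) extends the Neumann case from this one-parameter family of shapes to an infinite-dimensional one, and integrability plays no role in its proof. We follow \cite{HZ3} in showing that the competing domain is nearly circular and that its short orbits do not cancel in the wave trace.

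Other results in this direction are the following.
\begin{itemize}
\item[(i)] Colin de Verdi\`ere \cite{CdV} and Zelditch \cite{Z1} treated analytic domains with two symmetries. Zelditch \cite{Z2} treated one reflection, and Hezari and Zelditch \cite{HZ4} a central symmetry. In each case the competing domain is analytic, has the same symmetry, and satisfies nondegeneracy assumptions. The idea of separating Taylor coefficients by comparing iterates of one orbit comes from \cite{Z2}, where the problem without symmetry is raised.
\item[(ii)] Marvizi and Melrose \cite{MM} and Watanabe \cite{Wa} obtained determination results for special domains which extremize spectral invariants. Koval \cite{Ko} proved local determination of almost every ellipse.
\end{itemize}

\subsubsection{Other related works}
Theorem~\ref{thm:analytic} below is a converse to an estimate of Mart\'in, Ram\'irez-Ros and Tamarit-Sariol \cite{MRT}. It is a billiard analogue of Trubowitz's theorem on the gaps of Hill's operator \cite{Tr}, and we borrow from that theory the use of modified weights (see \cite{Po}). For Schr\"odinger operators, quantum corrections were used to recover potentials that are not even in \cite{CG} and, more recently, in \cite{We}. Radial symmetry was detected through an extremal property in \cite{DHV}. Noncongruent isospectral polygons were constructed in \cite{GWW}.

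\subsection{Organization of the Article}
\begin{itemize}
\item Section~\ref{sec:outline} describes the strategy.
\item Section~\ref{sec:wave} collects what we need about the wave trace.
\item Section~\ref{sec:analytic} shows that the spectrum detects analyticity.
\item Sections~\ref{sec:dihedral} and \ref{sec:generic} recover the Taylor series in cases (A) and (B).
\item Section~\ref{sec:proof} proves the results stated above.
\item Appendices~\ref{app:operators} and \ref{app:invisible} contain algebraic lemmas. Like Section~\ref{sec:generic}, they are not needed for (A).
\end{itemize}

\section{Outline of the proof of the Main Theorem}\label{sec:outline}

Let $\tilde\Omega$ be a smooth domain isospectral to $\Omega$. The heat invariants force it to be nearly circular. We then use two groups of singularities of the wave trace:
\begin{enumerate}
\item[(D1)] those created by the orbits of rotation number $1/q$, as $q\to\infty$;
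\item[(D2)] those created by finitely many iterates of one double normal.
\end{enumerate}

\noindent\textbf{Step 1 (using D1).} Since $\Omega$ is analytic, the lengths of its orbits of rotation number $1/q$ are exponentially close to one another. The same is then true in $\tilde\Omega$. Their spread controls the $q$-th Fourier coefficient of $\log\kappa$ in the Lazutkin parameter, so $\tilde\Omega$ is analytic.

\medskip
\noindent\textbf{Step 2 (using D2).} In case (A), a combination of the wave invariants of $\gamma$ and $\gamma^2$ is a definite quadratic form in the first Taylor coefficients of $\tilde\Omega$ that break the symmetry. These coefficients must therefore vanish. In case (B), the linearized wave invariants of five iterates form a system of five equations in four unknown series. Its range determines the Taylor series at which it was computed, and this leads to rational reconstruction formulas.

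\medskip
\noindent\textbf{Conclusion.} After an isometry the two boundaries are analytic and have a contact of infinite order, so they coincide.

\section{The wave trace near periodic orbits}\label{sec:wave}

\subsection{Orbits of bounded length}

The following fact is classical.

\begin{lemma}\label{lem:compact}
Let tables $\Omega_k$ converge to a table $\Omega$ in $\mathscr C^4$, and let $\gamma_k$ be periodic orbits of $\Omega_k$ with bounded lengths. Along a subsequence, either $\gamma_k$ has a fixed number of reflections and converges to a periodic orbit of $\Omega$, or $\gamma_k$ winds a fixed number $p$ of times, its chords shrink to points, and its length tends to $p|\partial\Omega|$.
\end{lemma}

\begin{proof}
A chord of length $\tau$ meets the boundary at angles $\varphi,\varphi_1$ with $\sin\varphi\asymp\tau$ and $|\log(\sin\varphi_1/\sin\varphi)|\le C\tau$, uniformly in $k$. So all the chords of $\gamma_k$ have comparable lengths. Along a subsequence they are bounded below or they all tend to zero.
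\end{proof}

We say that a table satisfies (NC) if its perimeter is not the length of a periodic orbit. By the lemma, this condition is $\mathscr C^4$-open. It implies that every periodic orbit whose length is close to the perimeter has, up to reversal, rotation number $1/q$ with $q$ large. The unit disk satisfies (NC), since the numbers $2q\sin(\pi p/q)$ are algebraic.

\subsection{Periodic orbits of rotation number $1/q$}

Let $\ell_q^-\le\ell_q^+$ be the extreme lengths of the periodic orbits with $q$ reflections that wind once. Marvizi and Melrose \cite{MM} proved that
\begin{equation}\label{eq:MM}
\ell_q^+-\ell_q^-=O(q^{-\infty}),\qquad \ell_q^+=|\partial\Omega|-c_\Omega\, q^{-2}+O(q^{-4}),\quad c_\Omega>0 .
\end{equation}
For large $q$ these orbits are the critical points of a smooth function $S_q(s)$, the length of the loop with $q$ links based at $s\in\partial\Omega$. Suppose that (NC) holds, that $q$ is large, and that $\rho$ is a test function supported near $[\ell_q^-,\ell_q^+]$. By \cite[Proposition 6.11]{MM}, as $\lambda\to+\infty$,
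\begin{equation}\label{eq:loop}
\int e^{i\lambda t}\rho(t)\Theta(t)\,dt\sim \lambda^{1/2}\sum_{k\ge0}\lambda^{-k}\int_{\partial\Omega}e^{i\lambda S_q(s)}a_k(s)\,ds .
\end{equation}
Here the $a_k$ are smooth, and $a_0$ is the product of a nonzero constant, a positive function, and $\rho\circ S_q$. For tables $\mathscr C^8$-close to the disk, \eqref{eq:loop} holds for all $q\ge2$ \cite[Section 5]{HZ3}.

The next lemma is usually deduced from a theorem of Soga (see \cite{HZ3}). We give a direct proof.

\begin{lemma}\label{lem:singular}
Under {\rm(NC)}, the wave trace is singular at $\ell_q^-$ and at $\ell_q^+$ for large $q$.
\end{lemma}

\begin{proof}
Suppose that $\Theta$ is smooth on the support of a function $\rho$ equal to $1$ near $\ell_q^-=\min S_q$. The function
$I(\lambda)=\sum_{k\le3}\lambda^{-k}\int e^{i\lambda(S_q-\ell_q^-)}a_k\,ds$
is holomorphic and bounded for $\operatorname{Im}\lambda\ge0$, $|\lambda|\geq1$, and it is $O(\lambda^{-4})$ as $\lambda\to+\infty$. The Phragm\'en--Lindel\"of principle, applied to $\lambda^4I(\lambda)\overline{I(-\bar\lambda)}$, gives $I(i\tau)=O(\tau^{-2})$. But the positivity of $a_0$ gives $|I(i\tau)|\ge c/\tau$ for large $\tau$, a contradiction. For $\ell_q^+$ use the lower half-plane.
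\end{proof}

\subsection{Wave invariants of a double normal}\label{sec:double}

After a similarity, a double normal joins $(0,0)$ to $(0,1)$, and the boundary near its ends is given by $y=f_1(x)$ and $y=1-f_2(x)$. Its \emph{jet} $\ff$ is the pair of Taylor series
\[
f_j(x)=\sum_{d\ge2}a_{j,d}\,x^d,\qquad j=1,2 .
\]
It is defined up to the group $\Gamma$ of order four generated by $x\mapsto-x$ and by the exchange of $f_1$ and $f_2$. We put
\[
\kappa_j=2a_{j,2},\qquad g_j=1-\kappa_j,\qquad G=g_1g_2=g^2 .
\]
The distance between points of the two arcs is
\[
H(x,x')=\big((1-f_1(x)-f_2(x'))^2+(x-x')^2\big)^{1/2}.
\]
Let $\mathcal H_r(x_0,\dots,x_{2r-1})$ be the length of the closed polygon whose vertices lie alternately on the two arcs. Its Hessian at $0$ has determinant $4(T_r(g)^2-1)$, where $T_r$ is the Chebyshev polynomial. The iterate $\gamma^r$ is \emph{nondegenerate} when this number is not zero.

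Put $\zeta=\sqrt{1-\xi^2}$. Applying the boundary operator to the plane waves $e^{i\lambda(x\xi\pm y\zeta)}$ on the graph of $f_j$ gives, up to a constant factor, the operators
\[
P_j^\pm c(x)=\int e^{i\lambda(x\xi\pm f_j(x)\zeta)}m_j^\pm\, c(\xi)\,d\xi,\qquad
m_j^\pm=\begin{cases}1&\text{(Dirichlet)},\\ \zeta\mp f_j'(x)\xi&\text{(Neumann)}.\end{cases}
\]
They are elliptic semiclassical Fourier integral operators near $x=\xi=0$. All inverses and traces below are taken microlocally there. Set
\[
R_j=(P_j^+)^{-1}P_j^-,\qquad U=e^{i\lambda\zeta},\qquad M=R_1UR_2U .
\]
The next statement is the trace formula for the monodromy operator \cite{ISZ,HZ1}. We derive it for this representation of $M$.

\begin{proposition}\label{prop:trace}
Suppose that $2r$ is not a multiple of the perimeter, and that the periodic orbits of length $2r$ are nondegenerate $r$-fold iterates of double normals. If $\rho$ equals $1$ near $2r$ and has small support, then
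\[
\int e^{i\lambda t}\rho(t)\Theta(t)\,dt=\frac1{2ir}\sum\partial_\lambda\tr M^r+O(\lambda^{-\infty}),
\]
where the sum runs over these double normals.
\end{proposition}

\begin{proof}
Let $\cB$ be the boundary operator, and let $E$ be the forward solution operator of the wave equation with prescribed boundary data, so that $\cB E=\mathrm{Id}$. A dot denotes the derivative along a deformation with outward normal velocity $n$. On solutions of the homogeneous problem, $\dot\cB$ equals $n\partial_\nu$ (Dirichlet) or $n\partial_t^2-\partial_sn\partial_s$ (Neumann). Expanding $E$ in eigenfunctions, we can therefore write the Hadamard formula of \cite[Lemma 1]{HZ2} as
\[
\dot\Theta(t)=-\tfrac t2\operatorname{Tr}_{\partial\Omega}(\dot\cB E)(t),\qquad t>0 .
\]
The right side is unchanged if $\cB$ is multiplied by a nonvanishing factor or the boundary is reparametrized.

By propagation of singularities, only the part of $E$ microlocalized along the given orbits contributes near $t=2r$. There $E$ is given by geometric optics (\cite{GM,PS}, \cite[Section 2]{HZ2}). At frequency $\lambda$, data $F$ on the first arc launch the wave of amplitude $(P_1^+)^{-1}F$. At the $r$-th return the outgoing amplitude is $c=M^r(P_1^+)^{-1}F$, and the boundary condition determines the incoming one. Applying $\dot\cB$ to the sum of these two waves gives
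\[
(\dot P_1^+-\dot P_1^-R_1^{-1})c=-P_1^+\dot R_1R_1^{-1}c .
\]
We take the trace and add the term coming from the second arc. The localized Fourier transform of $\dot\Theta/t$ is then the sum of the quantities $\frac12\tr(\dot MM^{r-1})=\frac1{2r}(\tr M^r)^{\textstyle\cdot}$. For the deformation by dilations, $\dot\Theta=-t\Theta'$ and $(\tr M^r)^{\textstyle\cdot}=\lambda\partial_\lambda\tr M^r$. The formula follows.
\end{proof}

The operator $M$ is conjugate to the product of $B_{12}=P_1^-U(P_2^+)^{-1}$ and $B_{21}=P_2^-U(P_1^+)^{-1}$. By stationary phase in $\xi$, these have kernels $(\lambda/2\pi i)^{1/2}e^{i\lambda H}b$, where $b$ is a classical symbol whose leading term equals $1$ at the origin. The Taylor coefficients of $b$ are polynomials in the $a_{j,d}$, since all the Hessians inverted so far have determinant $\pm1$. So $\tr M^r$ is an oscillatory integral with phase $\mathcal H_r$. With $h=i/\lambda$,
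\begin{equation}\label{eq:W}
\tr M^r\sim e^{2ir\lambda}z_rW_r(h),\qquad z_r=\frac{i^{-r}e^{i\pi\varsigma_r/4}}{2|T_r(g)^2-1|^{1/2}},\qquad \log W_r=\sum_{m\geq1}w_{r,m}h^m,
\end{equation}
where $\varsigma_r$ is the signature of the Hessian of $\mathcal H_r$. Each $w_{r,m}$ is a $\Gamma$-invariant polynomial in the $a_{j,d}$ and in $(T_r(g)^2-1)^{-1}$.

The moduli of $z_1$ and $z_2$ give $|G-1|$ and $|G|$, hence $G$. If $G>0$, their arguments give the common sign of $g_1$ and $g_2$: indeed $\varsigma_1=2\operatorname{sign}g_1$ when $G>1$, and $\varsigma_2=2\operatorname{sign}g_1$ when $G<1$.

\begin{definition}
Let $\cR\supset\{1,2\}$ be finite, and consider the real jets whose iterates of order $r\in\cR$ are nondegenerate. Such a jet $\ff$ is \emph{audible from $\cR$} if every other one with the same $z_r$ and $W_r$, $r\in\cR$, belongs to $\Gamma\ff$.
\end{definition}

We shall often use \emph{balanced variables}. Choose $g$ and $\alpha$ with $g_1\alpha^2=g_2\alpha^{-2}=g$, and put $x=\alpha X$ on the first arc and $x=\alpha^{-1}Y$ on the second. The Taylor coefficients become $V_{1,d}=\alpha^da_{1,d}$ and $V_{2,d}=\alpha^{-d}a_{2,d}$, and
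\begin{equation}\label{eq:H3}
H=1+\tfrac g2(X^2+Y^2)-XY-V_{1,3}X^3-V_{2,3}Y^3+\cdots .
\end{equation}

\section{Isospectral tables and analyticity}\label{sec:analytic}

\begin{theorem}\label{thm:analytic}
A Birkhoff table such that $\ell_q^+-\ell_q^-=O(e^{-cq})$ for some $c>0$ is analytic.
\end{theorem}

\begin{corollary}\label{cor:analytic}
Let $\Omega$ and $\tilde\Omega$ be isospectral Birkhoff tables satisfying {\rm(NC)}. If $\Omega$ is analytic, so is $\tilde\Omega$.
\end{corollary}

\begin{proof}
The perimeters agree, being heat invariants. By Lemma~\ref{lem:singular}, for large $q$ each of the numbers $\tilde\ell_q^\pm$ lies in an interval $[\ell_k^-,\ell_k^+]$ of $\Omega$. By \eqref{eq:MM} we have $k\asymp q$, and these intervals are separated by gaps of order $q^{-3}$. So both numbers lie in the same interval. Since $\Omega$ is analytic, the length of this interval is exponentially small in $k$, by \cite{MRT}.
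\end{proof}

\subsection{The action in the Lazutkin parameter}

Parametrize the boundary by $x\in\RR/2\pi\ZZ$, with $dx$ proportional to $\kappa^{2/3}ds$ \cite{La}. Let $\psi$ be the angle of the tangent and $v=\log\psi'$. After a dilation, $ds=e^{-2v}dx$. It suffices to show that $v$ is analytic.

Let $D(x,t)$ be the arc length minus the chord length between the parameters $x$ and $x+t$. For $0\le a\le1$ put
\[
\delta(a)=v(x+at)-v(x),\qquad \Psi(a)=\int_0^ae^{\delta},\qquad \tau=te^{v(x)},
\]
\[
A=\int_0^1e^{-2\delta},\qquad B=\int_0^1\!\!\int_0^1e^{-2\delta(a)-2\delta(b)}\,\frac{1-\cos\big(\tau(\Psi(a)-\Psi(b))\big)}{\tau^2}\,da\,db .
\]
The arc and the chord equal $te^{-2v(x)}$ times $A$ and $\sqrt{A^2-\tau^2B}$, respectively. Hence
\[
D=t^3\Phi,\qquad \Phi=\frac{B}{A+\sqrt{A^2-\tau^2B}} .
\]
This formula defines $D$ for any smooth periodic $v$ and small $t$. For small arguments, $\Phi$ is an absolutely convergent power series in $\delta$ and $\tau^2$, whose terms are integrals of products of values of $\delta$. It can therefore be evaluated in any commutative Banach algebra. At $\tau=0$ it equals $\frac12\min_c\int_0^1e^{-2\delta}(\Psi-c)^2$, and so
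\begin{equation}\label{eq:Phi}
\Phi=\tfrac1{24}+\int_0^1k(a)\delta(a)\,da+\Phi_2,\qquad k(a)=\tfrac18-\tfrac32\big(a-\tfrac12\big)^2 ,
\end{equation}
where each term of $\Phi_2$ contains two factors $\delta$ or a factor $\tau^2$. We have
\[
\int_0^1k=\int_0^1ak(a)\,da=0,\qquad \int_0^1k(a)e^{2\pi ia}\,da=-\frac3{4\pi^2}.
\]
In particular $\Phi(x,t)=\frac1{24}+O(t^2)$.

\subsection{A weighted estimate}

For $\sigma>0$ and real $N\ge0$ define
\[
\|f\|_s=\sup_{j\in\ZZ}\,(1+|j|)^se^{\sigma\min(|j|,N)}|\hat f_j| .
\]
These norms are invariant under translations. For $s\geq2$ they satisfy
\begin{equation}\label{eq:tame}
\|f_1f_2\|_s\le C_s(\|f_1\|_s\|f_2\|_2+\|f_1\|_2\|f_2\|_s),
\end{equation}
with $C_s$ independent of $\sigma$ and $N$.

\begin{lemma}\label{lem:key}
For every $\Lambda$ there are $C$ and $q_0$, independent of $\sigma$ and $N$, such that $\|v\|_6\le\Lambda$ implies
\[
|\hat v_q|\le Cq^2(\ell_q^+-\ell_q^-)+Cq^{-7}e^{-\sigma\min(q,N)},\qquad q\ge q_0 .
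\]
\end{lemma}

\begin{proof}
Put $\omega=2\pi/q$ and $\epsilon=e^{-\sigma\min(q,N)}$. Constants may depend on $\Lambda$, and $q$ is large. Let $v_*$ be the part of $v$ with frequencies $|j|\le q^2$, so that $\sup|v-v_*|\le Cq^{-10}\epsilon$.

\emph{Step 1: reduction to one variable.} We first work with $v_*$ in place of $v$. Let $\Pi$ be the average over the translations by multiples of $\omega$. Put $\nabla u=u(\cdot+\omega)-u$ and $\nabla_-u=u-u(\cdot-\omega)$. On $\ker\Pi$ both operators have inverses of norm $O(\omega^{-1})$, in any translation invariant norm.

Consider real $u\in\ker\Pi$ with $\|\nabla u\|_3\le K\omega^3$, where $K$ will be fixed shortly. Then $\|u\|_3=O(\omega^2)$. Each derivative of $v_*$ costs at most a factor $q^2$. So Taylor's series in $u$ shows that $v_*^{(m)}(x+at)$ is bounded in $\|\cdot\|_3$, for $m\le3$ and $0\le a\le1$, when it is evaluated at
\begin{equation}\label{eq:xt}
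x=\theta+u(\theta),\qquad t=\omega+\nabla u(\theta).
\end{equation}
Consequently $\delta$ and $\tau$ are $O(\omega)$, and the partial derivatives of $\Phi$ of order at most three are bounded in $\|\cdot\|_3$ at the points $(x,at)$. Write $D=t^3/24+Z$. Since $\Phi-\frac1{24}$ vanishes to second order at $t=0$, we get at the points \eqref{eq:xt}, in the norm $\|\cdot\|_3$,
\begin{equation}\label{eq:Z}
Z_x=O(\omega^5),\qquad Z_t,\ Z_{xx},\ Z_{xt}=O(\omega^4),\qquad Z_{tt}=O(\omega^3).
\end{equation}

The points $x_i=\theta+i\omega+u(\theta+i\omega)$ have action $\sum_{i=0}^{q-1}D(x_i,x_{i+1}-x_i)=q\,\Pi D$. The gradient of the action is $D_x-\nabla_-D_t$. Its $q$ components are equal exactly when
\begin{equation}\label{eq:fixed}
\nabla u=\frac4\omega\Big(\nabla_-^{-1}(1-\Pi)Z_x-(1-\Pi)\big(Z_t+\tfrac18(\nabla u)^2\big)\Big).
\end{equation}
At $u=0$ the right side has norm at most $C_1\omega^3$, with $C_1$ independent of $K$. By \eqref{eq:Z}, its Lipschitz constant as a function of $\nabla u$ is $O(\omega)$. Taking $K=2C_1$, we obtain a solution $u$. Let $\mathcal A_*(\theta)$ be its action.

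\emph{Step 2: the $q$-th harmonic.} By \eqref{eq:Z} and $\Pi\nabla u=0$,
\[
\big\|\mathcal A_*-q\omega^3\,\Pi\Phi(\cdot,\omega)\big\|_3\le Cq\,(\omega\cdot\omega^6+\omega^5\cdot\omega^2+\omega^4\cdot\omega^3)=O(\omega^6).
\]
At the points $(x,t)=(\theta,\omega)$ we have $\|\delta\|_6=O(1)$, $\|\delta\|_2=O(\omega)$ and $\|\tau\|_6=O(\omega)$. So $\|\Phi_2\|_6=O(\omega)$, by \eqref{eq:tame}. Taking the $q$-th Fourier coefficient and using \eqref{eq:Phi},
\begin{equation}\label{eq:harm}
(\hat{\mathcal A}_*)_q=-\frac{3}{2\pi}\,\omega^2\hat v_q+O(q^{-9}\epsilon).
\end{equation}

\emph{Step 3: return to $v$.} The function $v$ is bounded in $\mathscr C^3$, so \eqref{eq:Z} holds pointwise for $v$ too. For each $\theta$, equation \eqref{eq:fixed} therefore has a solution $(u_i)_{i\in\ZZ/q}$, which is smooth in $\theta$. Let $\mathcal A(\theta)$ be its action. Then $\mathcal A'(\theta)$ is $q$ times the common value of the components of the gradient. So the extrema of $\mathcal A$ are periodic orbits of length $|\partial\Omega|-\mathcal A$, and $|\hat{\mathcal A}_q|\le\ell_q^+-\ell_q^-$.

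Fix a large $K'$ and consider the convex set $\sum u_i=0$, $|u_{i+1}-u_i|\le K'\omega^3$. On this set the actions of $v$ and $v_*$ are strictly convex, by \eqref{eq:Z} and the inequality $\sum(u_{i+1}-u_i)^2\ge c\,\omega^2\sum u_i^2$. Their minima are thus $\mathcal A(\theta)$ and $\mathcal A_*(\theta)$. Hence
$|\mathcal A-\mathcal A_*|\le Cq\omega^3\sup|v-v_*|=O(q^{-12}\epsilon)$.
Together with \eqref{eq:harm}, this proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:analytic}]
Let $\Lambda_0$ be the value of $\|v\|_6$ for $N=0$, and apply Lemma~\ref{lem:key} with $\Lambda=2\Lambda_0+2$. If $\sigma\le c/2$, the bound in the lemma, multiplied by $(1+q)^6e^{\sigma\min(q,N)}$, is at most $1$ for all $q\geq q_1$, where $q_1$ is independent of $\sigma$ and $N$. Now fix $\sigma\le c/2$ with $e^{\sigma q_1}\le2$. Then $\|v\|_6\le\Lambda$ implies $\|v\|_6\le\max(2\Lambda_0,1)<\Lambda$. The norm is continuous in $N$, so $\|v\|_6\le\Lambda$ for all $N$. Thus $\hat v_j=O(e^{-\sigma|j|})$.
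\end{proof}

\section{Jets with dihedral symmetry}\label{sec:dihedral}

\begin{theorem}\label{thm:dihedral}
For the Neumann condition, every $\Gamma$-invariant jet with $\frac12<G\neq1$ is audible from $\{1,2\}$.
\end{theorem}

Throughout this section $\frac12<G\ne1$ and $r\in\{1,2\}$. We take $g$ with the sign of $g_1$, and $\alpha>0$. Put $T=2g^2-1>0$. In balanced variables the quadratic part of $\mathcal H_r$ is $\sum_{i\in\ZZ/2r}(gX_i^2-X_iX_{i+1})$. The inverse of its Hessian is the circulant matrix $C^{(r)}_{i-i'}$ given by
\begin{equation}\label{eq:C}
\big(C^{(1)}_0,C^{(1)}_1\big)=\frac{(2g^2,\,2g)}{4g(g^2-1)},\qquad
\big(C^{(2)}_0,C^{(2)}_{\pm1},C^{(2)}_2\big)=\frac{(T,\,g,\,1)}{4g(g^2-1)} .
\end{equation}

\subsection{Structure of the wave invariants}

We regard $w_{r,m}$ as a polynomial in the $a_{j,d}$ with $d\ge3$, and give $a_{j,d}$ the \emph{weight} $d-2$.

\begin{lemma}\label{lem:structure}
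{\rm(i)} The monomials of $w_{r,m}$ have weight at most $2m$. Those of weight $2m$ form the coefficient of $h^m$ in
\begin{equation}\label{eq:model}
\log\mathbb E\exp\Big(\frac2h\sum_{i\in\ZZ/2r}\ \sum_{d\ge3}V_{j(i),d}X_i^d\Big).
\end{equation}
Here $j(i)$ alternates between $1$ and $2$, and $\mathbb E$ is the formal Gaussian expectation with covariance $hC^{(r)}$.

{\rm(ii)} The part of $w_{r,1}$ which does not involve $a_{1,3},a_{2,3}$ equals
\[
r\Big(A\,\big(C_0^{(r)}\big)^2+\beta(\kappa_1+\kappa_2)\Big),
\]
where $A$ does not depend on $r$, and $\beta=-\frac14$ (Dirichlet) or $\beta=\frac34$ (Neumann).
\end{lemma}

\begin{proof}
A stationary phase expansion is obtained by rescaling the variables by $\varepsilon=\lambda^{-1/2}$ and expanding in $\varepsilon$. Put $x=\varepsilon y$ and $\xi=\varepsilon p$, with $p=-i\partial_y$, and let $F_j(y)=\sum_da_{j,d}\varepsilon^{d-2}y^d$. All the operators become formal series in $\varepsilon^2$ and in the quantities $a_{j,d}\varepsilon^{d-2}$. With $\chi=0$ (Dirichlet) or $\chi=1$ (Neumann),
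\begin{align*}
U&=e^{i\lambda}e^{-ip^2/2}\big(1-\tfrac i8\varepsilon^2p^4+O(\varepsilon^4)\big),\\
P_j^\pm&=e^{\pm iF_j}\Big(1\mp\tfrac i2\varepsilon^2F_jp^2-\chi\varepsilon^2\big(\tfrac12p^2\pm F_j'p\big)+O(\varepsilon^4)\Big).
\end{align*}
Using $e^{\pm iF}pe^{\mp iF}=p\mp F'$ and $F'p-pF'=iF''$, we find
\[
R_j=e^{-iF_j}\Big(1+i\varepsilon^2\big(F_jp^2+F_jF_j'^2+\chi F_j''\big)+O(\varepsilon^4)\Big)e^{-iF_j}.
\]
The terms with an explicit factor $\varepsilon^2$ contribute to $w_{r,m}$ in weights less than $2m$. If they are dropped, $\tr M^r$ becomes an integral with phase $\sum\big(\frac12(y_i-y_{i+1})^2-2F_{j(i)}(y_i)\big)$ and constant amplitude. This proves (i).

For (ii), take $a_{j,3}=0$. Then $e^{-2i\lambda}M$ is a perturbation of order $\varepsilon^2$ of a metaplectic operator $M_0$. We compute the first variation of $\log\tr M^r$ with Weyl symbols. The coefficients $a_{j,4}$ and the operator $U$ contribute homogeneous quartic symbols. For $F=\kappa_jy^2/2$, the correction in $R_j$ has Weyl symbol
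\begin{equation}\label{eq:weyl}
i\varepsilon^2\Big(Fp^2+FF'^2+iF'p+\big(\chi-\tfrac14\big)\kappa_j\Big).
\end{equation}
Each correction contributes $r$ times its mean with respect to the Weyl symbol of $M_0^r$, where the cyclic product is started at the place of that correction.

The Weyl symbol of $M_0^r$ is a Gaussian which is invariant under the linearized return map. This map has only one invariant quadratic form up to scale. So the covariance is $C_0^{(r)}$ times a matrix independent of $r$, and the quartic symbols give the term $A(C_0^{(r)})^2$. In the middle of a reflection, $(y,p)\mapsto(y,-p)$ conjugates the return map to its inverse, so $yp$ has mean zero. The constant term of \eqref{eq:weyl} is $h\beta\kappa_j$.
\end{proof}

\subsection{A definite quadratic form}

Let $d\ge3$. Suppose that the only nonzero coefficients in \eqref{eq:model} are $V_{j,d}=t_j$ and $V_{1,2d-2}=V_{2,2d-2}=s$. By Wick's formula, the covariance of $X_0^d$ and $X_i^d$ is $h^d\sum_kn_{d,k}C_0^{d-k}C_i^k$. The sum runs over $1\le k\le d$ with $k\equiv d \bmod 2$, and the $n_{d,k}$ are positive integers. Hence the coefficient of $h^{d-2}$ in \eqref{eq:model} is
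\begin{equation}\label{eq:coef}
r\big(C_0^{(r)}\big)^{d-1}\Big(4(2d-3)!!\,s+Q_{r,d}(t)\Big),
\end{equation}
where, by \eqref{eq:C},
\begin{align*}
Q_{1,d}(t)&=2C_0^{(1)}\sum_kn_{d,k}\Big(t_1^2+t_2^2+2g^{-k}t_1t_2\Big),\\
Q_{2,d}(t)&=2C_0^{(2)}\sum_kn_{d,k}\Big((1+T^{-k})(t_1^2+t_2^2)+4g^kT^{-k}t_1t_2\Big).
\end{align*}

\begin{lemma}\label{lem:definite}
For every $d\ge3$, the form $-g\,(Q_{2,d}-Q_{1,d})$ is positive definite on $\RR^2$.
\end{lemma}

\begin{proof}
We have
\[
-g\,(Q_{2,d}-Q_{1,d})=\frac1{2(1-g^2)}\sum_kn_{d,k}\big(A_k(t_1^2+t_2^2)+2B_kt_1t_2\big),
\]
with $A_k=T^{1-k}-1$ and $B_k=2(g^kT^{1-k}-g^{2-k})$. Here $A_1=B_1=0$, and for $k\geq2$ the number $A_k$ has the sign of $1-g^2$. It remains to show that $|A_k|\ge|B_k|$, strictly for $k\ge3$.

Put $b=|g|$. Since $b^2-T=1-g^2$, we have $|A_k|-|B_k|=\operatorname{sign}(1-g^2)\,\phi(k-1)$, where
\[
\phi(x)=T^{-x}-2b\,(b/T)^x+2b\,b^{-x}-1 .
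\]
This is a combination of four distinct real exponentials, so it has at most three real zeros. As $T=2b^2-1$, it vanishes at $-1$, $0$ and $1$. Its sign is therefore constant on $(1,\infty)$. As $x\to+\infty$ the dominant term is $T^{-x}$ if $b<1$, and $-1$ if $b>1$. So that sign is the sign of $1-g^2$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:dihedral}}

Let $\ff$ be $\Gamma$-invariant, and let $\tilde\ff$ have the same $z_r$ and $W_r$ for $r=1,2$. The two jets have the same $g$. Let $\alpha$ be the balancing factor of $\tilde\ff$, and let $t=(\tilde V_{1,3},\tilde V_{2,3})$. Then
\[
\tilde\kappa_1+\tilde\kappa_2=\kappa_1+\kappa_2-g(\alpha-\alpha^{-1})^2 .
\]
By the symmetry $x\mapsto-x$, the cubic coefficients enter $w_{r,1}$ only quadratically. Divide $w_{r,1}$ by $r(C_0^{(r)})^2$ and subtract the results for $r=2$ and $r=1$. This eliminates $A$. Comparing the two jets by means of Lemma~\ref{lem:structure} and \eqref{eq:coef}, and multiplying by $-g$, we get
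\begin{equation}\label{eq:first}
\beta g^2(\alpha-\alpha^{-1})^2\Big(\big(C_0^{(2)}\big)^{-2}-\big(C_0^{(1)}\big)^{-2}\Big)-g\,(Q_{2,3}-Q_{1,3})(t)=0 .
\end{equation}
We have $0<C_0^{(2)}/C_0^{(1)}<1$ and $\beta=\frac34$. So both terms are nonnegative, and $\alpha=1$. Thus $\ff$ and $\tilde\ff$ have the same quadratic terms.

Now write $\tilde\ff=\ff+\mathbf s+\mathbf t$, where $\mathbf s$ is $\Gamma$-invariant and $\mathbf t$ has zero average over $\Gamma$. Suppose that $\tilde\ff\ne\ff$. Let $d\ge3$ be the least integer such that the coefficient $s$ of $\mathbf s$ in degree $2d-2$, or the pair $t$ of coefficients of $\mathbf t$ in degree $d$, is not zero.

Expand $w_{r,d-2}(\tilde\ff)-w_{r,d-2}(\ff)$ in powers of $\mathbf s$ and $\mathbf t$. The terms of degree one in $\mathbf t$ vanish by $\Gamma$-invariance. The nonzero coefficients of $\mathbf s$ have weight at least $2d-4$, and those of $\mathbf t$ have weight at least $d-2$. By Lemma~\ref{lem:structure}(i), the difference therefore equals \eqref{eq:coef}. It vanishes for $r=1$ and $r=2$, so $Q_{2,d}(t)=Q_{1,d}(t)$. Lemma~\ref{lem:definite} gives $t=0$, and then $s=0$. This is a contradiction. \qed

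\begin{remark}\label{rem:dirichlet}
The boundary condition was used only in \eqref{eq:first}, whose two terms have opposite signs in the Dirichlet case. One of them vanishes as soon as $\tilde\ff$ is fixed by a nontrivial element of $\Gamma$. So part (A) of the Main Theorem holds for the Dirichlet spectrum among the smooth domains that have some nontrivial isometry. We do not know whether this restriction can be removed.
\end{remark}

\section{Jets without symmetry}\label{sec:generic}

In this section the boundary condition is Dirichlet or Neumann, and $\cR=\{1,2,4,5,7\}$. The space of real jets carries the product topology.

\begin{theorem}\label{thm:generic}
There is an open and dense set of real jets that are audible from $\cR$.
\end{theorem}

Let $\sR$ be the ring obtained from $\CC[a_{j,d}]$ by inverting $T_r(g)^2$ and $T_r(g)^2-1$ for $r\in\cR$. Let $\KK$ be an algebraic closure of its field of fractions. From now on $\ff$ is the jet over $\KK$ whose coefficients are the indeterminates $a_{j,d}$. The main step is the following reconstruction statement.

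\begin{proposition}\label{prop:field}
Every $\Gamma$-invariant polynomial in the $a_{j,d}$ is a rational function of $G$ and of finitely many $w_{r,m}$, $r\in\cR$.
\end{proposition}

\subsection{The linearized isospectral operator}

Put $x_0=x$ on the $j$-th arc, and let $S_{r,j}(x)$ be the critical value of $\mathcal H_r-2r$ with respect to the other variables. The Hessian in these variables is invertible over $\sR$, because its determinant is $\sinh2r\mu/\sinh\mu$ in balanced variables, where $g=\cosh\mu$. Let $\langle F\rangle_{r,j}$ denote the stationary phase expansion of $\int F(x,h)e^{-S_{r,j}(x)/h}dx$, divided by the leading term of $\int e^{-S_{r,j}(x)/h}dx$.

\begin{lemma}\label{lem:variation}
There are $b_{r,j}\in\sR[[x,h]]$ with $b_{r,j}(0,0)=1$ such that, for every variation $n=(n_1,n_2)$ of the jet with $dG(n)=0$,
\[
h\,dW_r(n)=2r\sum_{j=1,2}\langle n_jb_{r,j}\rangle_{r,j}.
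\]
\end{lemma}

\begin{proof}
The derivative of $\tr M^r$ in the direction $n_1$ is
\[
r\tr\Big[\big(\dot P_1^-(P_1^-)^{-1}-\dot P_1^+(P_1^+)^{-1}\big)(B_{12}B_{21})^r\Big].
\]
The first factor equals $\lambda n_1N_0+n_1'N_1$, where $N_0$ and $N_1$ are semiclassical pseudodifferential operators of order zero that do not depend on $n_1$. The Taylor coefficients of their symbols are polynomials in the $a_{j,d}$. Apply stationary phase in all the variables except $x_0$, and integrate the term $n_1'$ by parts. This gives the stated form, and the second arc is treated in the same way. The computation also applies to $n_j=1$, which shortens $\gamma^r$ at the rate $2r$. This fixes $b_{r,j}(0,0)=1$.
\end{proof}

We now use balanced variables, and denote either of them by $x$. To first order the critical polygon is $x_i=u_ix$, where $u_i=\cosh((r-i)\mu)/\cosh r\mu$. Hence
\[
S_{r,j}=s_rx^2+O(x^3),\qquad s_r=g-u_1=\sinh\mu\tanh r\mu .
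\]
For a homogeneous polynomial $p(X,Y)$ of degree $d\geq3$ put
\begin{equation}\label{eq:L}
L_{r,1}(p)=\sum_{0<i<2r,\ i\text{ odd}}\big(p(u_{i-1},u_i)+p(u_{i+1},u_i)\big),\qquad L_{r,2}(p)=L_{r,1}(p(Y,X)).
\end{equation}
If $H$ changes by $p$ plus terms of higher degree, then $S_{r,j}$ changes by $L_{r,j}(p)x^d+O(x^{d+1})$.

Define $\varphi_{r,j}(x)=x+O(x^2)$ by $S_{r,j}\circ\varphi_{r,j}=s_rx^2$. By \eqref{eq:H3}, its quadratic coefficient is $L_{r,j}(V_{1,3}X^3+V_{2,3}Y^3)/2s_r$. Put $y_r=T_r(g)^{-2}$. Summing the cubes of the $u_i$ gives
\begin{align*}
L_{r,1}(X^3)&=\tfrac12\tanh r\mu\,\big((4-y_r)\coth3\mu+3y_r\coth\mu\big),\\
L_{r,1}(Y^3)&=\tfrac12\tanh r\mu\,\big((4-y_r)/\sinh3\mu+3y_r/\sinh\mu\big).
\end{align*}
Therefore $\varphi_{r,j}=x+(e_j+c_jy_r)x^2+\cdots$, where $e_j$ does not depend on $r$ and
\begin{equation}\label{eq:c}
c_j=\frac{2g^3V_{j,3}+(3g^2-1)V_{3-j,3}}{(g^2-1)(4g^2-1)} .
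\end{equation}
This linear map is invertible over $\CC(g)$, so $c_1$ and $c_2$ are linearly independent over $\CC(g)$. The $y_r$ have distinct degrees in $g$. It follows that
\begin{equation}\label{eq:indep}
\text{the ten elements }c_jy_r\text{ are linearly independent over }\mathbb Q .
\end{equation}

We use the terminology of Appendix~\ref{app:operators}. Let $\mathcal G_r$ be the map which kills the odd powers of $x$ and sends $x^{2m}$ to $(2m-1)!!\,(h/2s_r)^m$. It is injective on even series. It satisfies $h\,\mathcal G_r=\mathcal G_r\circ(2s_rxI)$, where $I$ is integration from $0$. The change of variable $\varphi_{r,j}$ thus gives
\[
\langle n\,b_{r,j}\rangle_{r,j}=\mathcal G_r(F_{r,j}n),\qquad F_{r,j}=\mathcal V_{r,j}\,C_{\varphi_{r,j}},
\]
where $\mathcal V_{r,j}$ is a Volterra operator and $C_\varphi n=n\circ\varphi$. Let $\iota n(x)=n(-x)$, and write $\bar F=\iota F\iota$. By Lemma~\ref{lem:variation}, $h\,dW_r(n)=r\,\mathcal G_r(\sA n)_r$, where
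\[
(\sA n)_r=(1+\iota)\sum_jF_{r,j}n_j=\sum_j\big(F_{r,j}n_j+\bar F_{r,j}\,\iota n_j\big),\qquad n\in\KK[[x]]^2 .
\]
We call $(F_{r,j})_{r\in\cR}$ and $(\bar F_{r,j})_{r\in\cR}$ the four \emph{columns} of $\sA$. Their symbols are $e^{\pm(e_j+c_jy_r)\eta}$.

These symbols are linearly independent over $\KK((\eta))$. More generally, so are any five or fewer vectors $(e^{cy_r\eta})_{r}$ with distinct values of $c$. Indeed, the lowest term of a maximal minor is a nonzero multiple of a product of two Vandermonde determinants.

\subsection{The wave invariants determine the loop functions}

Let $\tilde\ff$ be the image of $\ff$ under an automorphism of $\KK$ which fixes $\CC$, $G$ and all the $w_{r,m}$, $r\in\cR$. Its coefficients are algebraically independent, so everything above applies to it, with the same $g$. We mark the corresponding objects with a tilde.

\begin{lemma}\label{lem:loops}
After possibly exchanging $\tilde f_1$ and $\tilde f_2$, there are invertible formal changes of variable $\psi_1,\psi_2$ such that $\tilde S_{r,j}=S_{r,j}\circ\psi_j$ for all $r\in\cR$ and $j=1,2$.
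\end{lemma}

\begin{proof}
\emph{Step 1: inclusion of ranges.} For every $n\in(x^3\KK[[x]])^2$ there is a derivation $\partial$ of $\KK$ over $\CC$ with $\partial\ff=n$, and it kills $G$. Applying it to $W_r(\ff)=W_r(\tilde\ff)$ shows that $\sA n$ lies in the range of $\tilde\sA$. A change of variable $x+O(x^2)$ on an arc, independent of $r$, affects neither this inclusion nor the conclusion. So we may assume that $e_j=\tilde e_j=0$.

\emph{Step 2: a consequence for symbols.} Let $E=(E_r)$ be a column of admissible operators such that $(1+\iota)En$ lies in the range of $\tilde\sA$ for all $n\in x^3\KK[[x]]$. We claim that $\sym E$ lies in the span of the symbols of the four columns $\tilde F^1,\dots,\tilde F^4$ of $\tilde\sA$.

If not, the symbol of one of the two columns $E^\pm=E\pm\bar E$ is outside this span. For $n$ with $\iota n=\pm n$ we can write $E^\pm n=\sum_k\tilde F^km_k$, with series $m_k$ depending linearly on $n$. Such $n$ form a space of infinite dimension. So there are nonzero $n$ for which $n$ and all the $m_k$ vanish to any prescribed order. This contradicts Lemma~\ref{lem:loss} for the matrix $(E^\pm,\tilde F^1,\dots,\tilde F^4)$.

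\emph{Step 3: matching the columns.} Fix $j$ and write $F_r=F_{r,j}$ and $c=c_j$. By Step 2, some column $\tilde F$ of $\tilde\sA$ has the same symbol $e^{cy_r\eta}$ as $F$. It has the form $\tilde F_r=\tilde{\mathcal V}_rC_{\tilde\varphi_r}$, and corresponds to loop functions $\tilde S_r(x)=\tilde S_{r,j'}(\pm x)$. Then
\[
Q_r:=\tilde F_r^{-1}F_r=\mathcal V_r\,C_{\vartheta_r},\qquad \vartheta_r=\varphi_{r,j}\circ\tilde\varphi_r^{-1}=x+O(x^3),
\]
with $\mathcal V_r$ a Volterra operator. So the coefficients $p_{r,k}$ of $Q_r-Q_1$ have degree at most $k/2$.

Suppose that they are not all zero, and let $\nu\geq0$ be the minimum of $k-\deg p_{r,k}$. The operators $(Q_r-Q_1)(x\partial_x)^\nu$ are admissible, and their symbols $\pi_r(\eta)$ are polynomials. We have $\pi_1=0$, while some $\pi_r$ is not zero. Step 2 applies to
\[
E_r=(F_r-\tilde F_rQ_1)(x\partial_x)^\nu,\qquad \sym E_r=\pi_r(\eta)e^{cy_r\eta}.
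\]
So the determinant formed by $\sym E$ and the four symbols $e^{\pm\tilde c_ky_r\eta}$ vanishes.

Expand this determinant. It has one term for each way of assigning $c$ to two rows $r,r'$ and the other three values $\pm\tilde c_k$ to the remaining rows. That term is $\pm(\pi_r-\pi_{r'})$ times an exponential. By \eqref{eq:indep} for $\tilde\ff$, these exponentials are distinct, hence linearly independent over $\KK[\eta]$. So all the $\pi_r$ are equal, a contradiction.

Thus $Q_r=Q_1$, and $C_{\vartheta_r}C_{\vartheta_1}^{-1}$ is a Volterra operator. This forces $\vartheta_r=\vartheta_1$, that is, $\tilde S_r=S_{r,j}\circ\vartheta_1$ for all $r$. Finally, $j\mapsto j'$ is a bijection because $c_1\ne\pm c_2$.
\end{proof}

\subsection{The loop functions determine the jet}

Call a homogeneous polynomial $p$ of degree $d$ \emph{pure} if it is a combination of $X^d$ and $Y^d$. Call it \emph{invisible} if, for $j=1,2$, the vector $(L_{r,j}(p))_{r\in\cR}$ is a multiple of $(s_r)_{r\in\cR}$. The part $H_d$ of degree $d\geq3$ in $H$ is $-V_{1,d}X^d-V_{2,d}Y^d$, plus terms depending on the coefficients of lower degree. Expanding the square root gives, modulo pure polynomials,
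\begin{align}
H_4&\equiv\tfrac g2(X^3Y+XY^3)-\tfrac14(1+g_1+g_2)X^2Y^2,\label{eq:H4}\\
H_5&\equiv-V_{1,3}X^4Y-V_{2,3}XY^4+\tfrac12\big(\alpha^{-2}V_{1,3}X^3Y^2+\alpha^2V_{2,3}X^2Y^3\big).\label{eq:H5}
\end{align}

\begin{proof}[Proof of Proposition~\ref{prop:field}]
The field $\KK$ is algebraically closed of characteristic zero. So an element of $\KK$ belongs to a given subfield if it is fixed by all the automorphisms over that subfield. It is therefore enough to prove that $\tilde\ff\in\Gamma\ff$, for $\tilde\ff$ as above. In Lemma~\ref{lem:loops} the quadratic terms give $\psi_j'(0)=\epsilon_j\in\{\pm1\}$.

We first show that $\epsilon_1=\epsilon_2$. Apply the derivation $\partial=\partial/\partial a_{1,5}$ to the identities $\tilde S_{r,j}=S_{r,j}\circ\psi_j$. If $3\le d\le5$ and $\partial\tilde H$ has no terms of degree less than $d$, we obtain $\partial\psi_j=O(x^{d-1})$, and
\[
\big(L_{r,j}(\partial\tilde H_d-\epsilon_j^d\,\partial H_d)\big)_r\ \text{ is a multiple of }(s_r)_r .
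\]
Now $\partial H_3=\partial H_4=0$. Lemma~\ref{lem:invisible}(a,c) and \eqref{eq:H4} give successively $\partial\tilde H_3=0$ and $\partial\tilde H_4=0$. Thus $\partial$ kills $\tilde g_1+\tilde g_2$, and hence $\tilde\alpha$. By \eqref{eq:H5}, $\partial\tilde H_5$ is pure. Lemma~\ref{lem:invisible}(b) then gives $\partial\tilde H_5=\epsilon_j\,\partial H_5\neq0$ for both values of $j$. So $\epsilon_1=\epsilon_2$. Choosing the sign of $\tilde\alpha$, we may assume that both equal $1$.

It follows that if $\tilde H-H$ has no terms of degree less than $d$, then $\psi_j=x+O(x^{d-1})$ and $\tilde H_d-H_d$ is invisible. By Lemma~\ref{lem:invisible}(a,c), $\tilde H_3=H_3$ and $\tilde H_4=H_4$. In particular $\tilde g_1+\tilde g_2=g_1+g_2$, so $\tilde\alpha^2=\alpha^{\pm2}$.

Suppose that $\tilde\alpha^2=\alpha^{-2}$, and put $p=\tilde H_5-H_5$. By \eqref{eq:H5}, the invisible polynomial $p(X,Y)+p(Y,X)$ equals
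\[
\tfrac12(\alpha^2-\alpha^{-2})(V_{1,3}-V_{2,3})(X^3Y^2+X^2Y^3)
\]
plus a multiple of $X^5+Y^5$. This contradicts Lemma~\ref{lem:invisible}(d).

So $\tilde\alpha=\pm\alpha$, and after applying $x\mapsto-x$ to $\tilde\ff$ if necessary, $\tilde\alpha=\alpha$. The lowest term of $\tilde H-H$ is then pure and invisible. By Lemma~\ref{lem:invisible}(b) it vanishes, and $\tilde\ff=\ff$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:generic}}

\emph{High coefficients.} Apply Lemma~\ref{lem:loss} to the four columns of $\sA$, over the ring $\sR[\alpha]$, where $\alpha^4=g_2/g_1$. We get an integer $\ell$ and a nonzero polynomial $\pi$ with coefficients in this ring. At any complex value of the jet and of $\alpha$, if $n$ has order exactly $d$ and $\pi(d)\neq0$, then $\sA n\not\equiv0$ modulo $x^{d+\ell}$. This residue class depends only on $n$ and on the $N_0$-jet, for some $N_0\geq2$ independent of $d$.

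The norm of the leading coefficient of $\pi$ is a nonzero element of $\sR$. The real jets at which it is defined and nonzero form an open dense set. Each of them has a neighborhood $\mathcal O$ and an integer $N\geq N_0$ such that $\pi(d)\ne0$ on $\mathcal O$ for all $d>N$.

Let $\ff_0\in\mathcal O$, and let $\ff_0+n$ have the same $N$-jet and the same $W_r$. If $n\neq0$, let $d>N$ be its order. Integrating Lemma~\ref{lem:variation} along the segment from $\ff_0$ to $\ff_0+n$ gives $\sA n\equiv0$ modulo $x^{d+\ell}$, which is impossible. So $n=0$.

\emph{Low coefficients.} Finitely many invariant polynomials $I_k$ separate the $\Gamma$-orbits of $N$-jets. By Proposition~\ref{prop:field}, there are polynomials $B$ and $B_k$ in $G$ and the $w_{r,m}$ such that $BI_k=B_k$ and $B\ne0$ in $\sR$. If $B(\ff_0)\ne0$, any jet with the same $z_r$ and $W_r$ as $\ff_0$ has the same $N$-jet, up to $\Gamma$. Hence the open dense subset $\mathcal O\cap\{B\neq0\}$ of $\mathcal O$ consists of audible jets. The union of these sets is the required one. \qed

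\section{Proof of the Main Theorem}\label{sec:proof}

Let $\cR=\{1,2,4,5,7\}$.

\begin{lemma}\label{lem:disk}
In a table $\mathscr C^4$-close to the unit disk, a periodic orbit whose length is close to $4r$, with $r\in\cR$, is the $r$-fold iterate of a double normal.
\end{lemma}

\begin{proof}
The only positive rational values of $\sin(\pi p/q)$ are $1$ and $\frac12$. So the only orbits of the disk with rational length are the iterates of diameters and of regular hexagons. As $3\nmid r$, only the $r$-fold diameters have length $4r$. By Lemma~\ref{lem:compact}, the given orbit is close to one of them.

Let $\theta_i$ be the angular coordinates of its vertices, lifted so that $\theta_{i+1}-\theta_i$ is close to $\pi$. Both $(\theta_i)$ and $(\theta_{i+2}-2\pi)$ are critical points of the length. Their difference has zero sum over a period, and it is annihilated by an average of Hessians. This average is close to the Hessian for the disk, which is a multiple of the cyclic second difference and is injective on vectors of zero sum. So the difference vanishes.
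\end{proof}

\begin{proposition}\label{prop:main}
If $n$ is large and $\mathcal N$ is small, the following holds. Let $\Omega\in\mathcal N$ be analytic, with a simple double normal whose jet is audible from a subset of $\cR$. Then every smooth domain $\tilde\Omega$ isospectral to $\Omega$ is congruent to $\Omega$.
\end{proposition}

\begin{proof}
\emph{Step 1: $\tilde\Omega$ is nearly circular and analytic.} We argue as in \cite[Section 2]{HZ3}. The heat invariants include the Euler characteristic, the perimeter and $\int\kappa^2ds$. So $\tilde\Omega$ is simply connected, and $\|\tilde\kappa-1\|_{L^2}=\|\kappa-1\|_{L^2}$ is small. By Melrose \cite{Me}, each Sobolev norm of $\tilde\kappa$ is bounded in terms of finitely many heat invariants. For large $n$, the $H^{10}$ norm is thus bounded uniformly over $\mathcal N$. By interpolation, a congruent copy of $\tilde\Omega$ is as $\mathscr C^8$-close to the disk as we wish. Both tables then satisfy (NC), and $\tilde\Omega$ is analytic by Corollary~\ref{cor:analytic}.

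\emph{Step 2: the corresponding double normals are nondegenerate.} Let $L$ be the length of the given double normal, and let $\rho$ be a cutoff near $2L$. By Lemma~\ref{lem:disk} and Proposition~\ref{prop:trace} for $\Omega$, the modulus of the left side of \eqref{eq:loop} has a positive limit.

Now apply \eqref{eq:loop} to $\tilde\Omega$, with $q=2$. The analytic function $\tilde S_2$ must have $2L$ as a critical value, and it cannot be constant. Consider a point where $\tilde S_2-2L$ vanishes to order exactly $k\geq2$. Up to a common constant, it contributes $\lambda^{1/2-1/k}$ times a number with positive real part, whose argument is $\pm\pi/2k$ for even $k$ and $0$ for odd $k$. So the contributions with the largest $k$ do not cancel, and this $k$ equals $2$. The double normals of $\tilde\Omega$ of length $L$ are thus nondegenerate. Let $G_1,\dots,G_m$ be their values of $G$.

\emph{Step 3: there is only one of them.} For all the double normals involved, $g$ is close to $-1$ and different from $-1$. Their iterates of order $r\in\cR$ are therefore nondegenerate, and Proposition~\ref{prop:trace} applies to both tables, by Lemma~\ref{lem:disk}. The signatures $(\varsigma_1,\varsigma_2)$ are $(0,-2)$ if $G<1$, and $(-2,-4)$ if $G>1$.

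Compare the leading terms in \eqref{eq:W}. For $r=1$ the two possible phases differ by a right angle, so all the $G_i$ lie on the same side of $1$ as $G$. Then $r=1$ and $r=2$ give
\[
\sum_i|G_i-1|^{-1/2}=|G-1|^{-1/2},\qquad \sum_iG_i^{-1/2}|G_i-1|^{-1/2}=G^{-1/2}|G-1|^{-1/2}.
\]
If $m\ge2$, the first identity forces the $G_i$ to be all larger than $G$, or all smaller. This contradicts the second identity. So $m=1$.

\emph{Step 4: conclusion.} By Proposition~\ref{prop:trace}, the two jets now have the same $z_r$ and $W_r$ for $r\in\cR$. So they agree after an isometry. The two support functions are analytic and have the same Taylor series at one point, hence they are equal.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
The jet of an axis of a dihedrally symmetric table is $\Gamma$-invariant. Near the disk its $G$ is close to $1$, and $G\neq1$ if the axis is simple. So (A) follows from Theorem~\ref{thm:dihedral} and Proposition~\ref{prop:main}.

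For (B), let $\mathcal J$ be the intersection of the sets given by Theorem~\ref{thm:generic} for the two boundary conditions. Let $\mathcal U$ consist of the tables of $\mathcal N$ that have a simple double normal with jet in $\mathcal J$. This set is open, and Proposition~\ref{prop:main} applies to its analytic elements.

To prove density, let $\psi_0$ be a direction of minimal width of a table of $\mathcal N$. Adding $-\varepsilon\cos2(\psi-\psi_0)$ to the support function makes the corresponding double normal simple. Its jet can be moved into $\mathcal J$ by an arbitrarily small change of finitely many coefficients, whatever happens to the others. This amounts to a small change of finitely many derivatives of the support function at $\psi_0$ and $\psi_0+\pi$. By Hermite interpolation, a small trigonometric polynomial achieves it.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
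Let $\tilde\Omega$ be isospectral and $\mathscr C^4$-close to $\Omega$. It satisfies (NC), so it is analytic by Corollary~\ref{cor:analytic}. The orbits $\gamma^r$, $r\in\cR$, are nondegenerate. By Lemma~\ref{lem:compact} and the implicit function theorem, the only orbit of $\tilde\Omega$ with length near $2rL$ is $\tilde\gamma^r$, where $\tilde\gamma$ is the double normal close to $\gamma$. By Proposition~\ref{prop:trace}, $\tilde\gamma$ has length $L$ and the same $z_r$ and $W_r$ as $\gamma$. Theorem~\ref{thm:dihedral} or Theorem~\ref{thm:generic} then shows that the tables are congruent. In a continuous isospectral family, the set of parameters at which the table is congruent to $\Omega$ is therefore open, and it is also closed.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ellipse}]
Consider the ellipse with semiaxes $1$ and $b<1$, and let $\gamma$ be its major axis. Then $1-L\kappa=1-2/b^2<-1$. The perimeter lies in $(4,8)$, so neither $4$ nor $8$ is a multiple of it.

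For each $q$, the other periodic orbits with $q$ reflections form a semialgebraic family. Outside finitely many values of $b$, their lengths are given by finitely many algebraic functions of $b$. These are strictly increasing by the first variation formula, since increasing $b$ moves every boundary point outward except the ends of $\gamma$. The perimeter is analytic in $b$ but not algebraic, as its expansion at $b=0$ contains $b^2\log b$. So, for $b$ outside a countable set, none of these lengths equals $4$, $8$ or the perimeter.

By Lemma~\ref{lem:compact}, these conditions persist in nearby tables. If such a table is dihedrally symmetric, its unique diameter is an axis.
\end{proof}

\appendix

\section{Operators on formal power series}\label{app:operators}

Consider operators on $\KK[[x]]$ of the form
\[
Px^d=\sum_{k\ge0}p_k(d)\,x^{d+k},
\]
where $p_k(D)$ is a rational function whose denominator is a product of factors $D+i$, with integers $i\geq1$. We call $P$ \emph{admissible} if $\deg p_k\le k$ for all $k$. Its \emph{symbol} is then
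\[
\sym P=\sum_{k\geq0}\big(D^{-k}p_k(D)\big)\big|_{D=\infty}\,\eta^k\in\KK[[\eta]].
\]
The coefficients of a product $PP'$ are $\sum_lp_{k-l}(D+l)p'_l(D)$, so the symbol is multiplicative. Conjugation by $\iota$ changes $\eta$ into $-\eta$.

For $\varphi=x+cx^2+\cdots$ we have $C_\varphi x^d=x^d\exp(d\log(\varphi/x))$. So $C_\varphi$ is admissible with symbol $e^{c\eta}$. If $c=0$, then $\deg p_k\le k/2$.

A \emph{Volterra operator} is the identity plus a formal linear combination of nonempty words in $x$ and $I$, where $Ix^d=x^{d+1}/(d+1)$. It satisfies $\deg p_k\le0$ and has symbol $1$. These operators form a group. The group is normalized by $C_\varphi$, because $C_\varphi xC_\varphi^{-1}=\varphi(x)$ and $C_\varphi IC_\varphi^{-1}=I\circ\varphi'(x)$. Finally, $C_\varphi$ is a Volterra operator only for $\varphi=x$: if $\varphi=x+cx^{m+1}+\cdots$, then $p_m=cD$.

\begin{lemma}\label{lem:loss}
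Let $P$ be a matrix of admissible operators, the columns of whose symbol are linearly independent over $\KK((\eta))$. There are an integer $\ell$ and a nonzero polynomial $\pi$ such that $Pn\not\equiv0$ modulo $x^{d+\ell}$ whenever the vector $n$ has order exactly $d$ and $\pi(d)\neq0$.

If the numerators of the $p_k$ have coefficients in a $\CC$-subalgebra of $\KK$, then $\pi$ can be chosen over that subalgebra, and the conclusion holds for each of its specializations to $\CC$.
\end{lemma}

\begin{proof}
The action of $P$ on $x^d\KK[[x]]/(x^{d+\ell})$ is given by the value at $D=d$ of the block triangular matrix $\mathsf M_\ell(D)=(p_{k-l}(D+l))_{0\le l\le k<\ell}$. Multiply the block $(k,l)$ by $D^{l-k}$ and set $D=\infty$. We obtain the matrix of multiplication by $\sym P$ modulo $\eta^\ell$. By the Smith normal form, its kernel has dimension bounded independently of $\ell$. The same is then true of the dimension $k_\ell$ of $\ker\mathsf M_\ell$ over $\KK(D)$.

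The vectors of $\ker\mathsf M_\ell$ whose first block vanishes form the kernel of $\mathsf M_{\ell-1}(D+1)$, which has dimension $k_{\ell-1}$. So $k_\ell$ is nondecreasing, and $k_\ell=k_{\ell-1}$ for some $\ell$. For this $\ell$, the projection $\mathrm{pr}$ onto the first block vanishes on $\ker\mathsf M_\ell$. Clearing denominators, we get an identity $\mathsf Z(D)\mathsf M_\ell(D)=\pi(D)\,\mathrm{pr}$, where $\mathsf Z$ and $\pi\ne0$ are polynomial over the given subalgebra. Both assertions follow.
\end{proof}

\section{Invisible polynomials}\label{app:invisible}

Here $g$ is transcendental over $\CC$, and $L_{r,j}$ is defined by \eqref{eq:L}.

\begin{lemma}\label{lem:invisible}
A homogeneous polynomial $p$ over $\KK$ is zero in each of the following cases:
\begin{enumerate}
\item[(a)] $p$ is pure, of degree $3$, and invisible;
\item[(b)] $p$ is pure, of degree $d\geq4$, and $(L_{r,j}(p))_r$ is a multiple of $(s_r)_r$ for one value of $j$;
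\item[(c)] $p$ is an invisible combination of $X^4$, $Y^4$ and $X^2Y^2$;
\item[(d)] $p$ is an invisible combination of $X^5+Y^5$ and $X^3Y^2+X^2Y^3$.
\end{enumerate}
\end{lemma}

\begin{proof}
Case (a) is the invertibility of \eqref{eq:c}. For the other cases we expand in $t=1/g$. We have $u_i=O(t^i)$ for $i\le r$, and $ts_r=1-tu_1$. For $r=1,2,4$ respectively,
\[
u_1=t,\qquad u_1=\tfrac12t+\tfrac14t^3+O(t^5),\qquad u_1=\tfrac12t+\tfrac18t^3+O(t^5).
\]
Put $m_r=L_{r,1}(p)/(2ts_r)$, and define the \emph{slope} of $p$ as the limit of
\[
\frac{m_2-m_4}{t^2(m_1-m_4)}
\]
as $t\to0$. If two polynomials have different slopes, their vectors $(L_{r,1})_r$ are linearly independent modulo $(s_r)_r$. For $d\ge4$, the leading terms are as follows.
\[
\renewcommand{\arraystretch}{1.25}
\begin{array}{c|c|c|c}
p&m_1-m_4&m_2-m_4&\text{slope}\\\hline
X^d\ \text{ or }\ X^d+Y^d& t^2/2& t^4/8&1/4\\
Y^d&(1-2^{1-d})\,t^d&d\,2^{-1-d}\,t^{d+2}&d/(2^{d+1}-4)\\
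X^2Y^2\ \text{ or }\ X^3Y^2+X^2Y^3&3t^2/4&t^4/8&1/6
\end{array}
\]
Since $d/(2^{d+1}-4)\le\frac17$, this proves (b) and (d). In case (c), the polynomial $p(X,Y)-p(Y,X)$ is pure and invisible, so it vanishes by (b). Then $p$ is a combination of $X^4+Y^4$ and $X^2Y^2$, whose slopes differ.
\end{proof}

\begin{thebibliography}{GWW}

\bibitem[AM]{AM} K.~G. Andersson and R.~B. Melrose, \emph{The propagation of singularities along gliding rays}, Invent. Math. 41 (1977).

\bibitem[ADK]{ADK} A. Avila, J. De Simoi and V. Kaloshin, \emph{An integrable deformation of an ellipse of small eccentricity is an ellipse}, Ann. of Math. 184 (2016).

\bibitem[CdV]{CdV} Y. Colin de Verdi\`ere, \emph{Sur les longueurs des trajectoires p\'eriodiques d'un billard}, in: G\'eom\'etrie symplectique et de contact, Hermann, 1984.

\bibitem[CG]{CG} Y. Colin de Verdi\`ere and V. Guillemin, \emph{A semi-classical inverse problem I: Taylor expansions}, in: Geometric aspects of analysis and mechanics, Birkh\"auser, 2011.

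\bibitem[DHV]{DHV} K. Datchev, H. Hezari and I. Ventura, \emph{Spectral uniqueness of radial semiclassical Schr\"odinger operators}, Math. Res. Lett. 18 (2011).

\bibitem[DKW]{DKW} J. De Simoi, V. Kaloshin and Q. Wei, \emph{Dynamical spectral rigidity among $\ZZ_2$-symmetric strictly convex domains close to a circle}, Ann. of Math. 186 (2017).

\bibitem[FKS]{FKS} C. Fierobe, V. Kaloshin and A. Sorrentino, \emph{A billiard table close to an ellipse is deformationally spectrally rigid among dihedrally symmetric domains}, arXiv:2511.20062.

\bibitem[GWW]{GWW} C. Gordon, D. Webb and S. Wolpert, \emph{Isospectral plane domains and surfaces via Riemannian orbifolds}, Invent. Math. 110 (1992).

\bibitem[GM]{GM} V. Guillemin and R.~B. Melrose, \emph{The Poisson summation formula for manifolds with boundary}, Adv. Math. 32 (1979).

\bibitem[HZ1]{HZ1} H. Hezari and S. Zelditch, \emph{Inverse spectral problem for analytic $(\ZZ/2\ZZ)^n$-symmetric domains in $\RR^n$}, Geom. Funct. Anal. 20 (2010).

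\bibitem[HZ2]{HZ2} H. Hezari and S. Zelditch, \emph{$C^\infty$ spectral rigidity of the ellipse}, Anal. PDE 5 (2012); numbering as in arXiv:1007.1741.

\bibitem[HZ3]{HZ3} H. Hezari and S. Zelditch, \emph{One can hear the shape of ellipses of small eccentricity}, Ann. of Math. 196 (2022).

\bibitem[HZ4]{HZ4} H. Hezari and S. Zelditch, \emph{Centrally symmetric analytic plane domains are spectrally determined in this class}, arXiv:2104.08534.

\bibitem[ISZ]{ISZ} A. Iantchenko, J. Sj\"ostrand and M. Zworski, \emph{Birkhoff normal forms in semi-classical inverse problems}, Math. Res. Lett. 9 (2002).

\bibitem[Kac]{Kac} M. Kac, \emph{Can one hear the shape of a drum?}, Amer. Math. Monthly 73 (1966).

\bibitem[Ko]{Ko} I. Koval, \emph{Local strong Birkhoff conjecture and local spectral rigidity of almost every ellipse}, arXiv:2111.12171.

\bibitem[La]{La} V.~F. Lazutkin, \emph{Existence of caustics for the billiard problem in a convex domain}, Izv. Akad. Nauk SSSR Ser. Mat. 37 (1973).

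\bibitem[MRT]{MRT} P. Mart\'in, R. Ram\'irez-Ros and A. Tamarit-Sariol, \emph{On the length and area spectrum of analytic convex domains}, Nonlinearity 29 (2016).

\bibitem[MM]{MM} S. Marvizi and R.~B. Melrose, \emph{Spectral invariants of convex planar regions}, J. Differential Geom. 17 (1982).

\bibitem[Me]{Me} R.~B. Melrose, \emph{Isospectral sets of drumheads are compact in $C^\infty$}, MSRI preprint, 1983.

\bibitem[PS]{PS} V. Petkov and L. Stoyanov, \emph{Geometry of reflecting rays and inverse spectral problems}, Wiley, 1992.

\bibitem[Po]{Po} J. P\"oschel, \emph{Hill's potentials in weighted Sobolev spaces and their spectral gaps}, Math. Ann. 349 (2011).

\bibitem[Sa]{Sa} P. Sarnak, \emph{Determinants of Laplacians; heights and finiteness}, in: Analysis, et cetera, Academic Press, 1990.

\bibitem[Tr]{Tr} E. Trubowitz, \emph{The inverse problem for periodic potentials}, Comm. Pure Appl. Math. 30 (1977).

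\bibitem[Wa]{Wa} K. Watanabe, \emph{Plane domains which are spectrally determined}, Ann. Global Anal. Geom. 18 (2000).

\bibitem[We]{We} Q. Wei, \emph{Generic spectral determination of semiclassical Schr\"odinger operators with $\ZZ_2$-symmetry}, arXiv:2608.11111.

\bibitem[Z1]{Z1} S. Zelditch, \emph{Spectral determination of analytic bi-axisymmetric plane domains}, Geom. Funct. Anal. 10 (2000).

\bibitem[Z2]{Z2} S. Zelditch, \emph{Inverse spectral problem for analytic domains, II: $\ZZ_2$-symmetric domains}, Ann. of Math. 170 (2009).

\end{thebibliography}

\end{document}
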